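\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\tH}{\widetilde H}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title[Boundary control of the Benjamin--Ono equation]{Boundary controllability of the Benjamin--Ono equation on an interval, with optimal cost}
\author{Claude}
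\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Benjamin--Ono equation on a bounded interval with one scalar control, the coefficient of the square root singularity of the solution at the right endpoint. The linearized system is exactly controllable in every time if and only if the length avoids an infinite discrete set. The cost of fast controls is then $e^{c/T}$, up to the value of $c$. For the same lengths, the nonlinear equation is locally exactly controllable in every time in the energy space, and also in $L^2$ in the class of weak solutions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $I=(-1,1)$, $a\in\R$ and $T>0$. The subject of this paper is the Benjamin--Ono (BO) equation on $I$, driven from the right endpoint. The linearized control system is
\be\label{LBO}
\left\{\begin{array}{cl}
y_t+ay_x-\cH y_{xx}=0 & \mbox{ in } (0,T)\times I,\\[4pt]
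y=0 & \mbox{ in } (0,T)\times(\R\setminus I),\\[4pt]
\gamma_+y=u & \mbox{ in } (0,T),\\[4pt]
y(0,\cdot)=y_0 & \mbox{ in } I,
\end{array}\right.
\ee
where $\cH$ is the Hilbert transform on $\R$, with symbol $-i\operatorname{sgn}\xi$, and $u\in L^2(0,T)$ is the control. Regular solutions vanish at $\pm1$ like the square root of the distance, and the role of the Neumann data is played by
\be\label{def-gamma}
\gamma_\pm y=\frac{\sqrt\pi}{2}\lim_{I\ni x\to\pm1}\frac{y(x)}{\sqrt{1\mp x}}.
\ee
The nonlinear system, for real-valued $y$, is
\be\label{BO}
y_t+ay_x-\cH y_{xx}+yy_x=0 \quad\mbox{ in } (0,T)\times I,
\ee
together with the last three lines of \eqref{LBO}. After a rescaling, the equation $y_t+y_x-\cH y_{xx}+yy_x=0$ on $(0,L)$ becomes \eqref{BO} with $a=L/2$. The value $a=0$ covers the equation without transport term on any interval.

Benjamin \cite{Be} and Ono \cite{On} derived the equation for long internal waves in deep fluids. Its control theory has been developed on the torus, with a distributed force. Linares and Ortega \cite{LO} treated the linearized equation. Linares and Rosier \cite{LR} proved local exact controllability in $H^s$ for $s>1/2$, and Laurent, Linares and Rosier \cite{LLR} reached $L^2$. See also \cite{Zh} for approximate controllability, and \cite{HK,CE} for initial-boundary value problems on a half-line.

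For the Korteweg--de Vries (KdV) equation, boundary control is classical. Rosier \cite{Ro} showed that one Neumann control gives exact controllability of the linearized equation precisely outside a set of critical lengths, and deduced local controllability of the nonlinear equation for non-critical lengths. The cost of fast controls, of the form $e^{c/\sqrt T}$, was obtained recently by Nguyen \cite{Ng} and by Niu and Xiang \cite{NX}. We know of no boundary controllability result for BO, even for the linearized equation in large time. Since $\cH$ is nonlocal, one cannot restrict a periodic solution to a subinterval, and the eigenvalue problem is not an ordinary differential equation. Moreover, the dispersion is too weak for the contraction argument used for KdV in $L^2$; compare \cite{MST}. We prove here the BO counterpart of Rosier's theorem, with the optimal order of the cost.

Let $(\cdot,\cdot)$ and $\|\cdot\|$ be the scalar product and the norm of $L^2=L^2(I)$. Let $\tH^\sigma$ be the space of functions of $H^\sigma(\R)$ that vanish outside $I$. Set
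$$
\Lambda y=(\cH y')|_I=\big((-\partial_x^2)^{1/2}y\big)|_I,\qquad Ay=(\Lambda y-ay)'.
$$
The energy space is $V=\tH^{1/2}$, with scalar product $(y,z)_V=(\Lambda y,z)$. We also set
$$
W=\{y\in V;\ \Lambda y\in H^{3/4}(I)\},\qquad \cD=\{y\in W;\ Ay\in L^2\},
$$
$$
X_T=C([0,T];L^2)\cap L^2(0,T;V),\qquad Z_T=L^4(0,T;\tH^{3/4}),
$$
with $\|y\|_W=\|\Lambda y\|_{H^{3/4}(I)}$. The limits \eqref{def-gamma} exist on $W$, and \eqref{LBO} has a unique solution $y\in X_T$ for all $y_0\in L^2$ and $u\in L^2(0,T)$; see Section \ref{sect-pre}. The critical set is
$$
\cN=\big\{a\in\R;\ A\varphi=i\lambda\varphi \mbox{ and } \gamma_+\varphi=\gamma_-\varphi=0 \mbox{ for some } \lambda\in\R,\ \varphi\in\cD\setminus\{0\}\big\}.
$$

Our result for the linearized system is the following.

\begin{theorem}\label{thm-L} Let $0<T\le1$.
\begin{itemize}
\item[a)] Let $a\notin\cN$. For all $y_0,y_1\in L^2$, there is a control $u$ such that the solution of \eqref{LBO} satisfies $y(T)=y_1$ and
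$$
\|u\|_{L^2(0,T)}\le e^{c_1/T}\big(\|y_0\|+\|y_1\|\big).
$$
\item[b)] Let $a\notin\cN$. There is a real $\varphi_0\in V$, with $\|\varphi_0\|=1$ and independent of $T$, such that for $T\le T_0$ every control steering $\varphi_0$ to $0$ in time $T$ satisfies
$$
\|u\|_{L^2(0,T)}\ge e^{c_2/T}.
$$
\item[c)] The set $\cN$ is contained in $[2,+\infty)$, is unbounded, and has no accumulation point in $\R$. It contains every eigenvalue of $\Lambda$ that has an odd eigenfunction in $V$. If $a\in\cN$, then \eqref{LBO} is not null controllable in any time.
\end{itemize}
The positive constants $c_1$, $c_2$, $T_0$ depend only on $a$.
\end{theorem}

Weak solutions of \eqref{BO} are defined in Definition \ref{def-sol}. A weak solution is called \emph{strong} if it belongs to $Z_T$. Strong solutions belong to $X_T$ and are determined by $y_0$ and $u$ (Proposition \ref{pro-NL}). In the next theorem, all functions are real.

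\begin{theorem}\label{thm-NL} Let $a\notin\cN$ and $0<T\le1$.
\begin{itemize}
\item[a)] If $y_0,y_1\in V$ and $\|y_0\|_V+\|y_1\|_V\le e^{-c_3/T}$, there is a control $u$ for which \eqref{BO} has a strong solution with $y(T)=y_1$, and
$$
\|u\|_{L^2(0,T)}\le e^{c_3/T}\big(\|y_0\|_V+\|y_1\|_V\big).
$$
The same statement holds with $V$ replaced by $L^2$ and ``strong'' by ``weak''.
\item[b)] For $T\le T_0$ there is $\eps_1(T)>0$ such that, if $0<\eps<\eps_1(T)$, every control steering $\eps\varphi_0$ to $0$ in time $T$ along a strong solution satisfies $\|u\|_{L^2(0,T)}\ge e^{c_2/T}\eps$.
\end{itemize}
The positive constant $c_3$ depends only on $a$.
\end{theorem}

\begin{remark}
The $n$-th eigenvalue of $\Lambda$ is $n\pi/2-\pi/8+O(1/n)$, and its eigenfunction is odd when $n$ is even \cite{KKMS}. Hence there are critical lengths $L=2k\pi-\pi/4+O(1/k)$, analogous to the lengths $2k\pi$ for KdV, while no $L<4$ is critical. We do not determine the other elements of $\cN$. We also do not prove uniqueness of weak solutions with $L^2$ data.
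\end{remark}

Let us describe the proofs. The dynamics of \eqref{LBO} with $u=0$ is dissipative, and we have no basis of eigenfunctions for it. The condition $\gamma_+y=\gamma_-y$, on the other hand, makes $A$ skew-adjoint, and a trajectory of the system with control $\gamma_+y-\gamma_-y$ is a trajectory of \eqref{LBO} provided that its traces are in $L^2$. Changing the boundary condition in this way, in order to apply the moment method of Fattorini and Russell \cite{FR}, is a technique of Nguyen \cite{Ng} for KdV; see also \cite{NX}, and \cite{CC,Li} for the conservative KdV system.

For KdV, that technique uses explicit asymptotics of the eigenfunctions. We use none. The gap between eigenvalues and the lower bound on the traces both come from a Pohozaev identity, of the type found by Ros-Oton and Serra \cite{RS}. We then steer only one eigenfunction at a time, and absorb the high frequencies by Kato smoothing, which is obtained with the multiplier $x$ as in \cite{Ro}. Weighted traces such as \eqref{def-gamma} also appear in the control of fractional heat and wave equations \cite{BWZ}, and in the extension theory of the fractional Laplacian \cite{BHM}.

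For the nonlinear equation, Kato smoothing gains half a derivative, and the energy space is the borderline case. We solve the Cauchy problem there by Tartar's nonlinear interpolation \cite{Ta}, which Bona and Scott \cite{BS} applied to KdV. Controllability then follows from a time iteration based on the bound $e^{c_1/T}$, in the spirit of \cite{LTT,Ma}.

Section \ref{sect-pre} sets up the problem and states two auxiliary propositions, which are proved in the appendices. Theorems \ref{thm-L} and \ref{thm-NL} are proved in Sections \ref{sect-L} and \ref{sect-NL}.

\section{Preliminaries}\label{sect-pre}

Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $a$. We set $\rho(x)=2+x$ and $(\cR y)(x)=y(-x)$. Then $A\cR=-\cR A$ and $\gamma_\pm\cR=\gamma_\mp$.

\subsection{Function spaces}

For $0\le\sigma\le2$, let $E^\sigma=\tH^\sigma$ and let $E^{-\sigma}=H^{-\sigma}(I)$ be its dual. Let $B$ be the positive fourth root of $\partial_x^4$ with clamped boundary conditions on $I$. Its $N$-th eigenvalue is $O(N)$ and $D(B^2)=\tH^2$. By interpolation (see \cite[Appendix B]{Mc}), $\|y\|_\sigma=\|B^\sigma y\|$ is an equivalent norm on $E^\sigma$ for $|\sigma|\le2$. We write $Q_r$ for the spectral projection of $B$ on $[0,r]$. We have $X_T\subset L^4(0,T;E^{1/4})$, with a constant independent of $T$.

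Multiplication by $\rho^{\pm1}$ is bounded on each $E^\sigma$. The operator $\partial_x$ maps $E^\sigma$ to $E^{\sigma-1}$ for $-1\le\sigma\le2$, and $\Lambda$ does so for $0\le\sigma\le1$. The Vishik--Eskin regularity theorem \cite{Es,Gr} states that
\be\label{shift}
\Lambda:E^\sigma\to E^{\sigma-1}\ \mbox{ is an isomorphism for } 1/2\le\sigma<1.
\ee
In particular, $W$ embeds compactly in $E^{3/4}$. We use the Sobolev product estimates
\be\label{prod}
\begin{array}{ll}
\|fg\|_{3/4}\le C\|f\|_{3/4}\|g\|_{3/4},\quad & \|fg\|_{1/4}\le C\|f\|_{3/8}\|g\|_{3/8},\\[4pt]
\|fg\|_{-1/4}\le C\|f\|\,\|g\|_{1/4}, & \|fg\|_{-3/4}\le C\|f\|\,\|g\|.
\end{array}
\ee
Finally, fix a test function $\psi_0$ of integral one. Writing any test function as $\psi=\chi'+(\int\psi)\psi_0$, with $\|\chi\|_{5/4}\le C\|\psi\|_{1/4}$, one obtains
\be\label{necas}
\|g\|_{-1/4}\le C\big(\|g'\|_{-5/4}+\|g\|_{-1}\big).
\ee

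\subsection{Traces and boundary conditions}

\begin{lemma}\label{lem-id}
For $y\in W$, the function $y/\sqrt{1-x^2}$ extends continuously to $\bar I$, and $\gamma_\pm$ are bounded on $W$. For $y,z\in W$ we have $\|y\|\le\|y\|_V$ and
\begin{align}
(Ay,z)+(y,Az)&=\gamma_+y\,\overline{\gamma_+z}-\gamma_-y\,\overline{\gamma_-z},\label{G}\\
(Ay,xz)+(xy,Az)&=\gamma_+y\,\overline{\gamma_+z}+\gamma_-y\,\overline{\gamma_-z}-2(y,z)_V+a(y,z).\label{P}
\end{align}
Here the pairings on the left are between $E^{-1/4}$ and $E^{1/4}$.
\end{lemma}

\begin{proof}
Let $U_n$ be the Chebyshev polynomials of the second kind, and set
$$
e_n=\sqrt{2/\pi}\;n^{-1}\sqrt{1-x^2}\;U_{n-1}(x)\quad\mbox{ for } n\ge1.
$$
The classical formulas for the finite Hilbert transform \cite[Section 4.3]{Tr} give $\Lambda e_n=\sqrt{2/\pi}\,U_{n-1}$. Polynomials are dense in $H^{3/4}(I)$, so the span of the $e_n$ is dense in $W$. Since $\Lambda\sqrt{1-x^2}=1$, the weak maximum principle yields
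$$
|y|\le C\|\Lambda y\|_{L^\infty}\sqrt{1-x^2}\le C\|y\|_W\sqrt{1-x^2}.
$$
The first assertions follow by density, and it suffices to check the others on the span of the $e_n$.

We have $\gamma_+e_n=1$, $\gamma_-e_n=(-1)^{n-1}$ and $(e_n,e_m)_V=\delta_{nm}/n$. If $y(\cos\theta)=\sum c_n\sin n\theta$, then $\|y\|^2\le\frac\pi2\sum|c_n|^2\le\frac\pi2\sum n|c_n|^2=\|y\|_V^2$. From
$$
U_{n-1}'=2\sum_{m<n,\ n-m\ \rm odd}mU_{m-1},\qquad xU_{n-1}'=(n-1)U_{n-1}+U_{n-2}',
$$
we find that $((\Lambda e_n)',e_m)$ equals $2$ if $m<n$ and $n-m$ is odd, and $0$ otherwise. Likewise, $((\Lambda e_n)',xe_m)$ equals $1-1/n$ if $m=n$, equals $2$ if $m<n$ and $n-m$ is even, and vanishes otherwise. This is \eqref{G} and \eqref{P} for $a=0$. The terms in $a$ follow by integration by parts.
\end{proof}

For $\kappa\in\{0,1\}$, let $A_\kappa$ be the restriction of $A$ to $\{y\in\cD;\ \gamma_+y=\kappa\gamma_-y\}$. Both domains contain $E^2$, on which $\gamma_\pm=0$ and $\|Ay\|\le C\|y\|_2$.

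\begin{lemma}\label{lem-gen}
The map $y\mapsto(y-Ay,\gamma_+y-\kappa\gamma_-y)$ is an isomorphism from $W$ onto $E^{-1/4}\times\C$. The operator $A_0$ generates a contraction semigroup $S(t)$ on $L^2$, and its adjoint is $-A$ on $\{y\in\cD;\ \gamma_-y=0\}$. The operator $A_1$ is skew-adjoint with compact resolvent.
\end{lemma}

\begin{proof}
The map $y\mapsto(\Lambda y)'$ sends $W$ onto $E^{-1/4}$ and has a one-dimensional kernel. The map $y\mapsto y+ay'$ is compact between these spaces. So the map of the statement is Fredholm of index zero. If $y$ is in its kernel, \eqref{G} gives $2\|y\|^2=(\kappa^2-1)|\gamma_-y|^2\le0$. It is thus an isomorphism.

Consequently $1-A_\kappa$ maps $D(A_\kappa)$ onto $L^2$, and so does $1+A_1=\cR(1-A_1)\cR$. By \eqref{G}, $A_0$ is maximal dissipative and $A_1$ is skew-adjoint. The maximal dissipative operator $\cR A_0\cR$ is contained in $A_0^*$ by \eqref{G}, hence equal to it.
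\end{proof}

Let $b_\kappa\in\cD$ be the real function such that $Ab_\kappa=b_\kappa$ and $\gamma_+b_\kappa-\kappa\gamma_-b_\kappa=1$. By \eqref{G}, $|\gamma_-b_0|<1$. Considering $b_0$ and $\cR b_0$, we see that $(\gamma_+,\gamma_-)$ maps $\cD$ onto $\C^2$.

\subsection{Solutions}

\begin{definition}\label{def-sol}
Let $f\in L^1(0,T;E^{-3/4})$ and $u,v\in L^2(0,T)$. A function $y\in L^2(0,T;V)$, weakly continuous from $[0,T]$ to $L^2$, is a \emph{solution} of $y_t=Ay+f$ with $\gamma_+y=u$ and $\gamma_-y=v$ if
\be\label{weak}
\frac{d}{dt}(y,\psi)+(y,A\psi)=u\,\overline{\gamma_+\psi}-v\,\overline{\gamma_-\psi}+(f,\psi)\quad\mbox{ in } (0,T),\mbox{ for all }\psi\in\cD.
\ee
Solutions of \eqref{LBO} correspond to $f=0$. \emph{Weak solutions} of \eqref{BO} correspond to $f=-\frac12(y^2)_x$, which lies in $L^1(0,T;E^{-3/4})$ by \eqref{prod}.
\end{definition}

The traces $u$ and $v$ are determined by $y$ and $f$, and by \eqref{G} they agree with \eqref{def-gamma} for classical solutions. Solutions on adjacent time intervals can be concatenated. Both \eqref{LBO} and \eqref{BO} are invariant under
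\be\label{rev}
y\mapsto\cR y(T-\cdot),
\ee
which exchanges the two traces.

\begin{lemma}\label{lem-lin}
Let $0<T\le1$, $y_0\in L^2$, $u\in L^2(0,T)$ and $f\in L^2(0,T;E^{-1/2})$. There is a unique solution of $y_t=Ay+f$ with $y(0)=y_0$ and $\gamma_+y=u$. With $v=\gamma_-y$, it satisfies $y\in X_T$,
\be\label{lin-est}
\|y\|_{X_T}+\|v\|_{L^2(0,T)}\le C\big(\|y_0\|+\|u\|_{L^2(0,T)}+\|f\|_{L^2(0,T;E^{-1/2})}\big),
\ee
and
\begin{align}
\frac{d}{dt}\|y\|^2+|v|^2&=|u|^2+2\re(f,y),\label{E1}\\
\frac{d}{dt}(\rho y,y)+2\|y\|_V^2+|v|^2&=3|u|^2+a\|y\|^2+2\re(f,\rho y).\label{E2}
\end{align}
\end{lemma}

\begin{proof}
Suppose that $y_0\in D(A_0)$, $u\in C_c^\infty(0,T)$ and $f\in C^1([0,T];L^2)$. Solving $z_t=A_0z+(u-u')b_0+f$ gives a classical solution $y=z+ub_0$. Then \eqref{G} and \eqref{P} yield \eqref{E1} and \eqref{E2}, and \eqref{lin-est} follows from \eqref{E2} and Gronwall's lemma. The general case follows by density. The difference of two solutions satisfies $\frac{d}{dt}(y,\psi)=(y,A_0^*\psi)$ for $\psi\in D(A_0^*)$. Testing it against the adjoint semigroup shows that it vanishes.
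\end{proof}

By polarization, two solutions $y,z$ with $f=0$ satisfy
\be\label{dual}
\frac{d}{dt}(y,z)=\gamma_+y\,\overline{\gamma_+z}-\gamma_-y\,\overline{\gamma_-z}.
\ee

\subsection{Two auxiliary results}

The first one concerns the conservative boundary condition and is proved in Appendix \ref{app-A}. Let $\Pi_R$ be the spectral projection of $A_1$ on $i[-R,R]$.

\begin{proposition}\label{pro-C}\
\begin{itemize}
\item[a)] For $R>0$ and $y\in V$, with $C$ locally bounded in $a\in\R$,
\be\label{HF}
\|y-\Pi_Ry\|\le CR^{-1/4}\|y\|_V.
\ee
\item[b)] If $a\notin\cN$, there is an orthonormal basis $(\varphi_k)_{k\in\Z}$ of $L^2$ such that $A_1\varphi_k=i\lambda_k\varphi_k$, the function $\varphi_0$ is real, $(\lambda_k)$ is increasing, $\lambda_{-k}=-\lambda_k$, and
\be\label{spec}
|\lambda_k-\lambda_n|\ge c|k-n|^2,\qquad|\lambda_k|\le Ck^2,\qquad|\gamma_+\varphi_k|\ge c.
\ee
\item[c)] If $a\notin\cN$, $n\in\Z$ and $0<T\le1$, there is a solution of $Y_t=AY$ with $Y(0)=\varphi_n$, $Y(T)=0$ and
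$$
\|\gamma_-Y\|_{L^2(0,T)}\le(1+|\lambda_n|)^2e^{C/T}.
$$
\end{itemize}
\end{proposition}

The second one concerns the Cauchy problem for \eqref{BO} and is proved in Appendix \ref{app-B}.

\begin{proposition}\label{pro-NL}
There is $\delta>0$ such that the following holds for $0<T\le1$ and real data.
\begin{itemize}
\item[a)] If $\|y_0\|\le\delta$ and $u=0$, then \eqref{BO} has a weak solution with
$$
\|y\|_{L^2(0,T;V)}+\|\gamma_-y\|_{L^2(0,T)}\le C\|y_0\|.
$$
\item[b)] If $y_0\in V$, $u\in C_c^\infty(0,T)$ and $\|y_0\|_V+\|u\|_{H^1(0,T)}\le\delta$, then \eqref{BO} has a strong solution with
$$
\|y\|_{Z_T}\le C\big(\|y_0\|_V+\|u\|_{H^1(0,T)}\big).
$$
\item[c)] For any $y_0\in L^2$ and $u\in L^2(0,T)$, there is at most one strong solution. It belongs to $X_T$, and Lemma \ref{lem-lin} applies to it with $f=-yy_x$. Moreover,
\be\label{f-strong}
\|f\|_{L^2(0,T;E^{-1/2})}\le C\|y\|_{Z_T}^2,\qquad(f,y)=0,\qquad|(f,\rho y)|\le C\|y\|\,\|y\|_V^2.
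\ee
\end{itemize}
\end{proposition}

\section{The linearized system -- Proof of Theorem \ref{thm-L}}\label{sect-L}

\noindent{\it Step 1: Proof of a).} Let $y$ solve \eqref{LBO} with $u=0$, and set $v=\gamma_-y$. We claim that
\be\label{obs}
\|y_0\|\le e^{C/T}\|v\|_{L^2(0,T)}.
\ee
Let $0<t<T/2$. Apply \eqref{dual} on $(t,t+T/2)$ to $y$ and to the solution given by Proposition \ref{pro-C} c) on that interval. Since $\gamma_+y=0$, this gives
$$
|(y(t),\varphi_n)|\le(1+|\lambda_n|)^2e^{C/T}\|v\|_{L^2(0,T)}.
$$
For $R\ge1$, there are at most $CR^{1/2}$ indices with $|\lambda_n|\le R$, by \eqref{spec}. Hence $\|\Pi_Ry(t)\|^2\le R^5e^{C/T}\|v\|^2_{L^2(0,T)}$. By \eqref{E1} and \eqref{HF},
$$
\|y_0\|^2\le\|y(t)\|^2+\|v\|^2_{L^2(0,T)}\le R^5e^{C/T}\|v\|^2_{L^2(0,T)}+CR^{-1/2}\|y(t)\|_V^2.
$$
Averaging over $t\in(0,T/2)$ and using \eqref{lin-est}, we get
$$
\|y_0\|^2\le R^5e^{C/T}\|v\|^2_{L^2(0,T)}+C_0R^{-1/2}T^{-1}\|y_0\|^2
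$$
for some $C_0\ge1$. The choice $R=(2C_0/T)^2$ proves \eqref{obs}.

Let $\Gamma u$ be the value at time $T$ of the solution of \eqref{LBO} with zero initial datum. Given $\xi\in L^2$, let $y$ be the solution with $y_0=\cR\xi$ and zero control, and set $z=\cR y(T-\cdot)$. Then $z(T)=\xi$ and $\gamma_-z=0$. By \eqref{dual}, $\Gamma^*\xi=\gamma_+z=\gamma_-y(T-\cdot)$, so \eqref{obs} says that $\|\xi\|\le e^{C/T}\|\Gamma^*\xi\|_{L^2(0,T)}$. Thus $\Gamma$ has a right inverse of norm at most $e^{C/T}$. Applying it to $y_1-S(T)y_0$ proves a). For real data, the real part of the control is also a control.

\medskip
\noindent{\it Step 2: Proof of b).} Let $\varphi_0$ be as in Proposition \ref{pro-C}. For $N\ge1$, set
$$
\psi(t)=\frac1{\alpha_0}\sum_{k=0}^N\alpha_ke^{i\lambda_kt}\varphi_k,\qquad\alpha_k=\frac{1}{\gamma_+\varphi_k}\prod_{0\le j\le N,\ j\ne k}\frac1{\lambda_k-\lambda_j}.
$$
Then $\psi_t=A\psi$, $(\varphi_0,\psi(0))=1$ and $\gamma_+\psi=\gamma_-\psi=:g$. The quantity $\alpha_0g(t)$ is the divided difference of $\lambda\mapsto e^{i\lambda t}$ at the nodes $\lambda_0,\dots,\lambda_N$. By the Hermite--Genocchi formula, its modulus is at most $t^N/N!$. By \eqref{spec}, $|\alpha_0|^{-1}\le C^N(N!)^2$. Therefore $\|g\|_{L^2(0,T)}\le(C_1NT)^N$ for some $C_1$. Taking $N=\lfloor1/(eC_1T)\rfloor$, we find $c_2,T_0>0$ such that
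\be\label{g-small}
3e^{c_2/T}\|g\|_{L^2(0,T)}\le1/2\quad\mbox{ for } T\le T_0.
\ee

Let $y$ solve $y_t=Ay+f$ with $y(0)=\eps\varphi_0$ and $y(T)=0$, where $\eps>0$, $f\in L^2(0,T;E^{-1/2})$ and $(f,y)=0$. Let $u,v$ be its traces, and suppose that $\|u\|_{L^2}\le e^{c_2/T}\eps$. By \eqref{E1}, $\|v\|_{L^2}\le\eps+\|u\|_{L^2}$. By \eqref{weak},
$$
-\eps=\int_0^T(u-v)\bar g\,dt+\int_0^T(f,\psi)\,dt.
$$
With \eqref{g-small}, this yields
\be\label{lower}
\frac\eps2\le\Big|\int_0^T(f,\psi)\,dt\Big|.
\ee
This is impossible for $f=0$, which proves b).

\medskip
\noindent{\it Step 3: Proof of c).} Let $a\in\cN$, and let $\lambda,\varphi$ be as in the definition of $\cN$, with $\|\varphi\|=1$. By \eqref{weak}, $|(y(t),\varphi)|$ is constant whatever the control. So no datum with $(y_0,\varphi)\ne0$ can be steered to $0$. By \eqref{P},
\be\label{crit}
a=2\|\varphi\|_V^2\ge2.
\ee

Now let $\chi\in V$ be odd and nonzero, with $\Lambda\chi=a\chi$. By \eqref{shift}, $\chi\in W$. The function $\varphi(x)=\int_{-1}^x\chi$ belongs to $H^1_0(I)$ and satisfies $(\Lambda\varphi)'=\Lambda\chi=a\varphi'$. Hence $\varphi\in\cD$ and $A\varphi=0$. By Lemma \ref{lem-id}, $|\varphi|\le C(1-x^2)^{3/2}$, so $\gamma_\pm\varphi=0$ and $a\in\cN$. These values of $a$ are unbounded, because $\Lambda$ defines a positive self-adjoint operator with compact resolvent on odd functions.

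Finally, suppose that $\cN$ has an accumulation point. By \eqref{crit} there is a smallest one, $a_*$. Choose distinct $a_j\in\cN$ tending to $a_*$. By \eqref{crit} and \eqref{HF}, the corresponding eigenvalues $i\lambda^{(j)}$ are bounded.

Let $K(a)=(1-A_1)^{-1}$, viewed as a function of $a$. The isomorphism of Lemma \ref{lem-gen} is affine in $a$, so $K(a):L^2\to W$ is real analytic in $a$. Choose $\eta>0$ smaller than all the numbers $|1-i\lambda^{(j)}|^{-1}$, and such that the circle $|z|=\eta$ avoids the spectrum of the compact operator $K(a_*)$. For $a$ near $a_*$, let $P(a)$ be the Riesz projection of $K(a)$ for the part of the spectrum outside this circle. It is analytic and has constant finite rank $m\ge1$. Fix a basis $\xi_1,\dots,\xi_m$ of the range of $P(a_*)$, and set
$$
D(a)=\det\big(\gamma_+K(a)^lP(a)\xi_p\big)_{1\le l,p\le m}.
$$
The operator $K(a)$ is invertible on the range of $P(a)$. By the Cayley--Hamilton theorem, $D(a)=0$ if and only if $\gamma_+$ vanishes on a nonzero $K(a)$-invariant subspace of this range. Equivalently, this range contains an eigenfunction of $A_1$ with zero traces. Thus $D(a_j)=0$ for large $j$. By analyticity, $D$ vanishes near $a_*$. So $\cN$ contains a neighborhood of $a_*$, which contradicts the minimality of $a_*$. \qed

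\section{The nonlinear system -- Proof of Theorem \ref{thm-NL}}\label{sect-NL}

\noindent{\it Step 1: A superlinear reduction of the state.} We show that there is $K\ge1$ with the following property. If $0<\tau\le1$ and $0<\eps:=\|y_0\|_V\le e^{-K/\tau}$, there are $\tau'\in(0,\tau)$ and a strong solution on $(0,\tau')$, starting from $y_0$, such that
\be\label{step}
\|y(\tau')\|_V\le\eps^{21/20},\qquad\|u\|_{L^2(0,\tau')}\le e^{K/(30\tau)}\eps,\qquad\|y\|_{Z_{\tau'}}\le\eps^{1/2}.
\ee
The constants $C$ below do not depend on $K$, which is taken large.

By Theorem \ref{thm-L}, there is a real control $\tilde u$, supported in $[\tau/4,\tau/2]$ and with $\|\tilde u\|_{L^2}\le e^{C/\tau}\eps$, such that the solution $Y$ of \eqref{LBO} vanishes for $t\ge\tau/2$. Fix a nonnegative $\theta\in C_c^\infty(0,1)$ of integral one, and let $\eta=\eps^{1/3}\le\tau/8$. Set
$$
Y_\eta(t)=\int_0^1\theta(s)Y(t+\eta s)\,ds,\qquad u(t)=\int_0^1\theta(s)\tilde u(t+\eta s)\,ds.
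$$
Then $Y_\eta$ solves the linear equation with control $u\in C_c^\infty(0,\tau)$, and $Y_\eta(t)=0$ for $t\ge\tau/2$. Moreover,
$$
\|u\|_{L^2}\le e^{C/\tau}\eps,\qquad\|u\|_{H^1}\le e^{C/\tau}\eps^{2/3}.
$$
Splitting $y_0$ by means of $Q_r$ with $r=\eta^{-1/2}$, we get
$$
\|Y_\eta(0)-y_0\|\le\sup_{0\le t\le\eta}\|S(t)y_0-y_0\|\le2\|y_0-Q_ry_0\|+\eta\|AQ_ry_0\|\le C\eta^{1/4}\eps.
$$

Proposition \ref{pro-NL} b) provides a strong solution $y$ of \eqref{BO} with data $y_0$ and $u$, such that $\|y\|_{Z_\tau}\le e^{C/\tau}\eps^{2/3}$. By \eqref{lin-est} and \eqref{f-strong},
$$
\|y-Y_\eta\|_{X_\tau}\le C\eps^{13/12}+e^{C/\tau}\eps^{4/3}\le e^{C/\tau}\eps^{13/12}.
$$
Since $Y_\eta=0$ on $(\tau/2,\tau)$, there is $\tau'$ in this interval such that $\|y(\tau')\|_V\le e^{C/\tau}\eps^{13/12}$. As $\frac{13}{12}-\frac{21}{20}=\frac1{30}$, we obtain \eqref{step} for $K$ large.

\medskip
\noindent{\it Step 2: Proof of a).} Let $\tau_j=(20/21)^jT/84$, so that $\sum_{j\ge0}\tau_j=T/4$. Suppose that $\eps_0:=\|y_0\|_V\le e^{-K/\tau_0}$. Apply Step 1 repeatedly, with $\tau=\tau_j$ at stage $j$, and stop if the state vanishes. The $V$-norm $\eps_j$ of the state at the start of stage $j$ satisfies
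$$
\eps_j\le\eps_0^{(21/20)^j}\le e^{-K/\tau_j},
$$
so the construction can be continued. The control $u_j$ of stage $j$ satisfies $\|u_j\|_{L^2}\le\eps_j^{29/30}$. Since $\frac{29}{30}\cdot\frac{21}{20}>1$, we have $\sum_{j\ge1}\|u_j\|_{L^2}\le C\eps_0$. Together with the bound on $u_0$ in \eqref{step}, this shows that the concatenated control has norm at most $e^{C/T}\eps_0$.

The $Z$-norms of the pieces are summable. By \eqref{E1} and \eqref{f-strong}, the concatenated solution tends to $0$ in $L^2$ at a time not exceeding $T/4$, and $\|\gamma_-y\|_{L^2}^2=\|y_0\|^2+\|u\|^2_{L^2}$. Extending it by zero, we obtain a strong solution on $(0,T/2)$ that goes from $y_0$ to $0$, with both traces bounded in $L^2$ by $e^{C/T}\|y_0\|_V$.

Suppose instead that $y_0\in L^2$ and $\|y_0\|\le e^{-c_3/T}$. We first follow the weak solution of Proposition \ref{pro-NL} a) until a time $t_0<T/4$ at which $\|y(t_0)\|_V\le CT^{-1/2}\|y_0\|$. For $c_3$ large, the previous construction applies from time $t_0$. This gives a weak solution on $(0,T/2)$ that goes from $y_0$ to $0$, with both traces bounded by $e^{C/T}\|y_0\|$.

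In both cases, we perform the same construction from $\cR y_1$ and apply \eqref{rev}. This yields a solution on $(T/2,T)$ that goes from $0$ to $y_1$, with the same kind of bound on its traces. Concatenation proves a).

\medskip
\noindent{\it Step 3: Proof of b).} Fix $T\le T_0$. Let $y$ be a strong solution from $\eps\varphi_0$ to $0$ with $\|u\|_{L^2}\le e^{c_2/T}\eps$, and let $f=-yy_x$. By \eqref{E1} and \eqref{f-strong}, $\sup_t\|y(t)\|\le C_T\eps$. For small $\eps$, the cubic term in \eqref{E2} can then be absorbed, so $\|y\|_{L^2(0,T;V)}\le C_T\eps$. By \eqref{prod}, $\|f\|_{L^1(0,T;E^{-3/4})}\le C_T\eps^2$. Now \eqref{lower} gives $\eps\le C_T\eps^2$, which is false for small $\eps$. \qed

\appendix

\section{Proof of Proposition \ref{pro-C}}\label{app-A}

\subsection{A biorthogonal family}

The following lemma is a variant of standard constructions; see \cite{FR,TT,Li}. We include a proof because we assume no asymptotic expansion of the frequencies.

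\begin{lemma}\label{lem-bi}
Let $(\lambda_k)_{k\in\Z}$ be real numbers with $|\lambda_k-\lambda_n|\ge c|k-n|^2$, and let $0<T\le1$. For each $n$ there is $\theta_n\in C_c^\infty(0,T)$ such that
$$
\int_0^T\theta_n(t)e^{-i\lambda_kt}\,dt=\delta_{nk}\quad\mbox{ for all } k,\qquad\|\theta_n\|_{H^2}\le(1+|\lambda_n|)^2e^{C/T},
$$
where $C$ depends only on $c$.
\end{lemma}

\begin{proof}
The entire function $\Phi_n(z)=\prod_{k\ne n}\big(1-z/(\lambda_k-\lambda_n)\big)$ satisfies
$$
|\Phi_n(z)|\le\prod_{j\ge1}\Big(1+\frac{|z|}{cj^2}\Big)^2\le e^{C_0|z|^{1/2}},\qquad C_0=2\pi/\sqrt c.
$$
Set $C_1=e(C_0+1)^2$, $m=\lceil4C_1/T\rceil$, $\beta_j=C_1/(j+m)^2$, and
$$
M(z)=\prod_{j\ge1}\frac{\sin\beta_jz}{\beta_jz}.
$$
Since $\sum\beta_j\le T/4$, the function $M$ has exponential type at most $T/4$. For real $\xi$, each factor has modulus at most $1$, and at least $(C_0+1)|\xi|^{1/2}-m-1$ indices satisfy $\beta_j|\xi|\ge e$. Hence
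$$
|\Phi_n(\xi)M(\xi)|\le e^{m+1}e^{-|\xi|^{1/2}}.
$$
By the Paley--Wiener theorem, $e^{-i(z-\lambda_n)T/2}(\Phi_nM)(z-\lambda_n)$ is the Fourier transform of a smooth function $\theta_n$ supported in $[T/4,3T/4]$. This transform takes the value $\delta_{nk}$ at $\lambda_k$. The bound on $\theta_n$ follows from Plancherel's theorem.
\end{proof}

\subsection{Proof of Proposition \ref{pro-C}}\

\noindent{\it Step 1: Proof of a).} Since $Q_ry\in E^2\subset D(A_1)$,
$$
\|y-\Pi_Ry\|\le\|y-Q_ry\|+R^{-1}\|AQ_ry\|\le C\big(r^{-1/2}+R^{-1}r^{3/2}\big)\|y\|_V.
$$
Take $r=R^{1/2}$.

\medskip
\noindent{\it Step 2: Proof of b).} Since $a\notin\cN$, no eigenfunction of $A_1$ has zero trace. In particular, the eigenvalues are simple. Complex conjugation shows that the spectrum is symmetric. As in Lemma \ref{lem-gen}, $A$ is Fredholm of index one from the even part of $W$ to the odd part of $E^{-1/4}$. Its kernel thus contains a nonzero real even function, which belongs to $D(A_1)$. This gives the announced indexing, with $\lambda_0=0$.

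By \eqref{P} and \eqref{HF},
$$
2|\gamma_+\varphi_k|^2=2\|\varphi_k\|_V^2-a\ge c|\lambda_k|^{1/2}-a.
$$
As no trace vanishes, $\inf_k|\gamma_+\varphi_k|>0$.

For $k\ge0$, choose $y$ in the span of $\varphi_k$ and $\varphi_{k+1}$ with $\|y\|=1$ and $\gamma_\pm y=0$. By \eqref{HF} and \eqref{P},
$$
c\lambda_k^{1/2}-a\le2\|y\|_V^2-a=-2\re(Ay-i\lambda_ky,xy)\le2(\lambda_{k+1}-\lambda_k).
$$
The eigenvalues are simple and tend to infinity, so $\lambda_{k+1}-\lambda_k\ge c(1+\lambda_k^{1/2})$ for all $k\ge0$, with a smaller $c$. It follows that $\lambda_{k+1}^{1/2}-\lambda_k^{1/2}\ge c$. By symmetry, this implies $|\lambda_k-\lambda_n|\ge c|k-n|^2$ for all $k,n\in\Z$.

For $k\ge1$, we have $\|Ay\|\le Ck^2\|y\|$ on the span of the first $2k+1$ eigenfunctions of $B$. By the min-max principle, $A_1$ has at least $2k+1$ eigenvalues of modulus at most $Ck^2$. Hence $\lambda_k\le Ck^2$.

\medskip
\noindent{\it Step 3: Proof of c).} Let $h=-\theta_n/\overline{\gamma_+\varphi_n}$, with $\theta_n$ given by Lemma \ref{lem-bi}. Let $z$ be the classical solution of
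$$
z_t=A_1z+(h-h')b_1,\qquad z(0)=\varphi_n,
$$
and set $Y=z+hb_1$. Then $Y_t=AY$ and $\gamma_+Y-\gamma_-Y=h$. By \eqref{G},
$$
\frac{d}{dt}(Y,\varphi_k)=i\lambda_k(Y,\varphi_k)+h\,\overline{\gamma_+\varphi_k}.
$$
The moment conditions on $\theta_n$ therefore give $Y(T)=0$. Since $A_1$ generates a unitary group, Duhamel's formula for $z$ and $z_t$ yields $\|z\|+\|z_t\|\le C(1+|\lambda_n|+\|h\|_{H^2})$. By Lemma \ref{lem-gen},
$$
|\gamma_-Y|\le C\big(\|z-Az\|+|h|\big)\le C\big(1+|\lambda_n|+\|h\|_{H^2}\big).
$$
The conclusion follows from Lemma \ref{lem-bi} and \eqref{spec}. \qed

\section{Proof of Proposition \ref{pro-NL}}\label{app-B}

In this appendix all functions are real, and the constants do not depend on $n$, $r$ or $t\le T\le1$.

\subsection{An energy estimate}

For $p,z\in E^{3/4}$, integration by parts and density give
$$
((pz)_x,\rho z)=\tfrac12(\rho p_x-p,z^2),\qquad(zz_x,z)=0,\qquad(zz_x,\rho z)=-\tfrac13\int_Iz^3.
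$$
By \eqref{prod} and interpolation, $\|z^2\|_{1/4}\le C\|z\|^{1/2}\|z\|_V^{3/2}$. Also $V\subset L^4(I)$. Hence
\be\label{tri}
|((pz)_x,\rho z)|\le C\|p\|_{3/4}\|z\|^{1/2}\|z\|_V^{3/2},\qquad|(zz_x,\rho z)|\le C\|z\|\,\|z\|_V^2.
\ee
For $n\ge1$, we regularize the nonlinearity in a way that respects the weight $\rho$:
$$
F_n(p,z)=\rho^{-1}Q_n\big(\rho\,(p\,Q_nz)_x\big),\qquad N_n(y)=\tfrac12F_n(Q_ny,y).
$$
Then $(F_n(p,z),\rho z)=((p\,Q_nz)_x,\rho\,Q_nz)$. Since the $Q_n$ are contractions on each $E^\sigma$, the bounds \eqref{tri} also hold for $F_n(p,z)$ and $N_n(z)$ in place of $(pz)_x$ and $zz_x$.

\begin{lemma}\label{lem-diff}
Let $p\in Z_t$. Suppose that $z\in X_t$ solves $z_t=Az-F_n(p,z)$, or that $z\in X_t\cap Z_t$ solves $z_t=Az-(pz)_x$. Then
$$
\|z\|_{X_t}\le C\big(\|z(0)\|+\|\gamma_+z\|_{L^2(0,t)}\big)\exp\big(C\|p\|_{Z_t}^4\big).
$$
\end{lemma}

\begin{proof}
By \eqref{prod}, the source term belongs to $L^2(0,t;E^{-1/2})$, so \eqref{E2} holds. By \eqref{tri} and Young's inequality, its last term is at most $\|z\|_V^2+C\|p\|_{3/4}^4\|z\|^2$. Apply Gronwall's lemma.
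\end{proof}

\subsection{Proof of Proposition \ref{pro-NL}}\

\noindent{\it Step 1: Proof of c).} The estimates \eqref{f-strong} follow from \eqref{prod} and the computations above. In particular, Lemma \ref{lem-lin} applies to a strong solution. For two strong solutions $y,\tilde y$ with the same data, apply Lemma \ref{lem-diff} with $z=y-\tilde y$ and $p=(y+\tilde y)/2$.

\medskip
\noindent{\it Step 2: The regularized problem and the proof of a).} Consider
\be\label{reg}
y_t=Ay-N_n(y),\qquad\gamma_+y=u,\qquad y(0)=y_0.
\ee
The map $N_n$ is quadratic and continuous on $L^2$. So Lemma \ref{lem-lin} and the contraction principle give a unique local solution. While $\|y(t)\|$ stays small, \eqref{tri} allows us to absorb the nonlinear term in \eqref{E2}. Consequently, if $\|y_0\|+\|u\|_{L^2}$ is small, independently of $n$, the solution $y_n$ exists on $[0,T]$ and
\be\label{reg-est}
\|y_n\|_{X_T}+\|\gamma_-y_n\|_{L^2(0,T)}\le C\big(\|y_0\|+\|u\|_{L^2(0,T)}\big).
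\ee

Test functions in $E^2$ have zero traces, so the equation in \eqref{reg} holds in $E^{-2}$. By \eqref{prod}, $\partial_ty_n$ is bounded in $L^\infty(0,T;E^{-2})$. By the Arzel\`a--Ascoli theorem and interpolation, a subsequence of $(y_n)$ converges to some $y$ in $C([0,T];E^{-1})$ and in $L^2(0,T;E^{3/8})$. We may also assume that $\gamma_-y_n$ converges weakly in $L^2(0,T)$. By \eqref{prod}, $N_n(y_n)\to\frac12(y^2)_x$ in $L^1(0,T;E^{-3/4})$. Passing to the limit in \eqref{weak}, we see that $y$ is a weak solution of \eqref{BO}, with the bounds of \eqref{reg-est}. This proves a).

\medskip
\noindent{\it Step 3: Proof of b).} By Step 2, it suffices to bound $y_n$ in $Z_T$ uniformly in $n$. Fix $n$, a small $\eps>0$, and $u\in C_c^\infty(0,T)$ with $\|u\|_{H^1}\le\eps$. Let $\mathcal B=\{y_0\in V;\ \|y_0\|_{1/2}\le\eps\}$, and set
$$
m(t)=\sup\big\{\|Q_ny\|_{Z_t};\ y\mbox{ solves \eqref{reg} with } y_0\in\mathcal B\big\}.
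$$
Since $\|Q_ny\|_{3/4}\le n^{3/4}\|y\|$, the function $m^4$ is Lipschitz, and $m(0)=0$. We claim that
\be\label{claim}
m(t)\le1\quad\Longrightarrow\quad\|y\|_{Z_t}\le C\eps\ \mbox{ for all } y_0\in\mathcal B.
\ee
For small $\eps$, the claim and the continuity of $m$ give $m(T)\le1$, hence $\|y\|_{Z_T}\le C\eps$, which proves b).

Assume that $m(t)\le1$ and let $y_0\in\mathcal B$. For $r\ge1$, let $y^r$ solve \eqref{reg} with the same control and with initial datum $Q_ry_0\in\mathcal B\cap E^2$. Then $z=y-y^r$ solves $z_t=Az-F_n(p,z)$, with $p=Q_n(y+y^r)/2$ and $\gamma_+z=0$. Lemma \ref{lem-diff} gives $\|z\|_{X_t}\le C\|y_0-Q_ry_0\|$. The operator $A$ maps $E^{1/4}$ to $E^{-7/4}$, and $\|F_n(p,z)\|_{-7/4}\le C\|p\|\,\|z\|$ by \eqref{prod}. Therefore
\be\label{low}
\|\partial_t(y-y^r)\|_{L^4(0,t;E^{-7/4})}\le C\|y_0-Q_ry_0\|.
\ee

The function $y^r-ub_0$ solves a semilinear equation with generator $A_0$, smooth nonlinearity, and initial datum in $D(A_0)$. Thus $y^r\in C^1([0,T];L^2)$ by \cite[Theorem 6.1.5]{Pa}. Its derivative $w=\partial_ty^r$ is the solution of
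$$
w_t=Aw-F_n(Q_ny^r,w),\qquad\gamma_+w=u',\qquad w(0)=AQ_ry_0-N_n(Q_ry_0).
$$
To see this, solve the linear problem with source $-\partial_tN_n(y^r)$ and these data, integrate \eqref{weak} in time, and use uniqueness in Lemma \ref{lem-lin}. Since $\|qq_x\|\le C\|q\|\,\|q\|_2$ for $q\in E^2$, we have $\|w(0)\|\le C\|Q_ry_0\|_2$. Lemma \ref{lem-diff} now gives
\be\label{high}
\|\partial_ty^r\|_{L^4(0,t;E^{1/4})}\le C\big(\|Q_ry_0\|_2+\eps\big).
\ee

Set $\Delta_0=Q_1$ and $\Delta_j=Q_{2^j}-Q_{2^{j-1}}$ for $j\ge1$. Using \eqref{low} and \eqref{high} with $r=2^j$, we obtain
$$
\|\Delta_jy_t\|_{L^4(0,t;E^{-5/4})}\le C\Big(2^{j/2}\|y_0-Q_{2^j}y_0\|+2^{-3j/2}\|Q_{2^j}y_0\|_2+2^{-3j/2}\eps\Big).
$$
For $\beta>0$, we have $\sum_{2^j<\beta}2^j+\sum_{2^j\ge\beta}2^{-3j}\beta^4\le C\beta$. Expanding $y_0$ in eigenfunctions of $B$, we see that the squares of the right-hand sides have a sum at most $C\eps^2$. By orthogonality and the triangle inequality in $L^2(0,t)$,
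\be\label{yt}
\|y_t\|^2_{L^4(0,t;E^{-5/4})}\le\sum_{j\ge0}\|\Delta_jy_t\|^2_{L^4(0,t;E^{-5/4})}\le C\eps^2.
\ee

Finally, $(\Lambda y)_x=y_t+ay_x+N_n(y)$. By \eqref{shift}, \eqref{necas} and \eqref{prod}, at almost every time,
$$
\|y\|_{3/4}\le C\|\Lambda y\|_{-1/4}\le C\big(\|y_t\|_{-5/4}+\|y\|+\|y\|\,\|y\|_{1/4}\big).
$$
Together with \eqref{yt} and \eqref{reg-est}, this proves \eqref{claim}. \qed

\end{document}
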